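# The Bhatia–Kittaneh and Pedersen commutator conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a nonnegative operator monotone function on $[0,\infty)$. We prove that
$$|||f(A)X-Xf(B)|||\le |||f(|AX-XB|)|||$$
for positive $A,B$, every contraction $X$ and every unitarily invariant norm. This settles a conjecture of Bhatia and Kittaneh. The inequality holds, as a submajorization, for measurable operators affiliated with any semifinite von Neumann algebra. We also prove that $\|f(A)X-Xf(B)\|\le f(\|AX-XB\|)$ for $\|X\|\le 1$ in every normed bimodule over a C\*-algebra. Both results contain Pedersen's conjecture $\|[A^{1/2},X]\|\le\|X\|^{1/2}\|[A,X]\|^{1/2}$.

## 1. Introduction

A basic problem in the theory of symmetric norms is to decide how much of the subadditivity of a concave function survives for noncommuting operators. Bourin and Hiai [5] study this in finite von Neumann algebras. Their Theorem 3.2 gives the Rotfel'd-type inequality
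$$|||f(B+C)|||-|||f(B)|||\le |||f(C)|||\qquad(B,C\ge0)$$
for nonnegative concave $f$ and every symmetric norm.

From now on, $f:[0,\infty)\to[0,\infty)$ is continuous and operator monotone. For such $f$ the difference can be moved inside the norm. Ando [1], extending a result of Birman, Koplienko and Solomyak [4], proved that
$$|||f(A)-f(B)|||\le|||f(|A-B|)|||$$
for positive matrices. See [7] for measurable operators. This paper proves the two conjectured commutator forms of Ando's inequality.

### Previous results

Bhatia and Kittaneh [3] asked whether
$$|||f(A)X-Xf(B)|||\le C\,|||f(|AX-XB|)|||\qquad(A,B\ge 0,\ \|X\|\le1)\tag{1}$$
holds with $C=1$. They proved it with $C=5/4$, which is the best general constant I know of. For unitary $X$, the case $C=1$ is Ando's theorem.

The case $f(t)=\sqrt t$ and $A=B$, in the operator norm, is an older conjecture that appears in Pedersen [11]. For this case Pedersen obtained the constant $2/\sqrt\pi$ (see [10]). Loring and Vides [10] obtained the constant $1$ under the additional assumptions $0\le A\le1$ and $\|[A,X]\|\ge1/4$. Related estimates are due to Boyadzhiev [6].

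The strongest previous result for the operator norm is due to Herrera [9]. He proved
$$|||f(A)X-Xf(B)|||\le C\,f(|||AX-XB|||)\qquad(A,B\ge0,\ |||X|||\le1)\tag{2}$$
for all unitarily invariant norms with $C=1.01975$, and he gave a separate estimate for the square root. The conjectured constant in (2) is again $1$. Inequalities (1) and (2) coincide for the operator norm, but differ for other norms.

### New results

Let $\mathcal M$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$. Write $\mu_t(T)$ for the generalized singular numbers of a $\tau$-measurable operator [8], and put
$$\|T\|_{(t)}=\int_0^t\mu_s(T)\,ds .$$
We write $S\prec_w T$ if $\|S\|_{(t)}\le\|T\|_{(t)}$ for all $t>0$.

**Theorem A.** *Let $A,B$ be positive $\tau$-measurable operators and let $X\in\mathcal M$ be a contraction. Then*
$$f(A)X-Xf(B)\ \prec_w\ f(|AX-XB|).$$

By Ky Fan's dominance theorem, (1) therefore holds with $C=1$. It also holds for every fully symmetric norm on a diffuse finite von Neumann algebra, by [5, Proposition 6.4].

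A *normed bimodule* over a unital C\*-algebra $\mathcal A$ is a unital $\mathcal A$-bimodule $E$ with a norm satisfying $\|aTb\|_E\le\|a\|\,\|T\|_E\,\|b\|$. Examples are $\mathcal A$ itself, matrices with a unitarily invariant norm, and a finite von Neumann algebra with any symmetric norm in the sense of [5].

**Theorem B.** *Let $E$ be a normed bimodule over $\mathcal A$. If $A,B\in\mathcal A$ are positive and $X\in E$ satisfies $\|X\|_E\le1$, then*
$$\|f(A)X-Xf(B)\|_E\le f(\|AX-XB\|_E).$$

Thus (2) holds with $C=1$. Both theorems are sharp for every $f$ with $f(0)=0$: take scalars, with $X=1$ and $B=0$.

### Method

Both theorems reduce to the function $t/(1+t)$. For Theorem A we pass from $A$ to $A(1+A)^{-1}=(A^{-1}+1)^{-1}$ in two steps. With $X$ self-adjoint, these correspond to the splitting
$$1=\tfrac14(1+X^2)+\tfrac14(3-X^2).$$
The first summand is handled by Ando's argument, combined with a variant of the Cayley transform idea of [3]. This step also brings the norm of the commutator down to at most $2$. That bound is what allows us to add the second summand continuously, under the control of a new trace inequality (Proposition 2).

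Theorem B has an independent proof, given in Section 6. A reader interested only in Pedersen's conjecture needs just formula (3) and that section.

## 2. Standard facts

Put $\phi_s(t)=t/(1+st)$ for $s,t\ge0$, so that $\phi_r\circ\phi_s=\phi_{r+s}$. Replacing $f$ by $f-f(0)$ only strengthens both theorems, so we assume $f(0)=0$. Löwner's theorem [2, Chapter V] then gives a positive measure $\nu$ with
$$f(t)=\int_{[0,\infty)}\phi_s(t)\,d\nu(s).\tag{3}$$
For a bounded positive argument the integral converges in norm.

We use the following properties of singular numbers [8, Lemma 2.5, Corollary 2.8, Lemma 3.4 and Theorem 4.4].

- $\mu_t$ is monotone on positive operators and is $1$-Lipschitz for the operator norm. Also $\mu_t(aTb)\le\|a\|\,\mu_t(T)\,\|b\|$.
- If $T\ge0$ and $h$ is continuous and nondecreasing with $h(0)=0$, then $\mu_t(h(T))=h(\mu_t(T))$ and $\tau(h(T))=\int_0^\infty h(\mu_t(T))\,dt$.
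- If $T_n\to T$ in measure, then $\mu_t(T)\le\liminf\mu_t(T_n)$.
- Each $\|\cdot\|_{(t)}$ satisfies the triangle inequality.

When $\tau$ is finite we use two more facts about bounded self-adjoint elements. The first is Klein's inequality: for a convex $C^1$ function $\Phi$,
$$\tau(\Phi(C))-\tau(\Phi(Z))\ge\tau\big(\Phi'(Z)(C-Z)\big).\tag{4}$$
The second is the chain rule: for a $C^1$ function $H(r,z)$ and a norm-$C^1$ path $Z_r$,
$$\frac d{dr}\tau(H(r,Z_r))=\tau(\partial_rH(r,Z_r))+\tau\big(\partial_zH(r,Z_r)\dot Z_r\big).\tag{5}$$
For polynomials, (5) follows from the trace property. The general case follows by $C^1$ approximation.

## 3. A scalar lemma

Set
$$L=\log(2+\sqrt3),\qquad \omega=\frac{\pi}{2L},\qquad\theta_n=\frac{n\pi}{L}=2n\omega .$$
Then $\cosh L=2$, $\sinh L=\sqrt3$ and $\tanh(L/2)=1/\sqrt3$. Define a smooth function on $\mathbb R$ by
$$\Gamma(x)=\frac{\cosh x-e^{-i\omega x}}{i\sinh x}.$$
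The next lemma is an interpolation formula with alternating coefficients, in the spirit of M. Riesz's proof of Bernstein's inequality.

**Lemma 1.** *There is an absolutely summable real sequence $(c_n)_{n\in\mathbb Z}$ such that*
$$\Gamma(x)=-\frac{2ix}{\sqrt3\,L}+\sum_{n\in\mathbb Z}c_ne^{-i\theta_nx}\quad(|x|\le L),\qquad c_0-\sum_{n\ne0}|c_n|=\frac1{\sqrt3}.$$

*Proof.* We have $\Gamma(-x)=\overline{\Gamma(x)}$ and $\Gamma(L)=(1-2i)/\sqrt3$. Hence $\widetilde\Gamma(x)=\Gamma(x)+2ix/(\sqrt3L)$ takes the value $1/\sqrt3$ at both $L$ and $-L$. Its Fourier coefficients
$$c_n=\frac1{2L}\int_{-L}^L\widetilde\Gamma(x)e^{i\theta_nx}\,dx$$
are real. For $n\neq0$ define
$$\Lambda_n(F)=-\frac12\int_{-L}^LF''(x)\big(1-(-1)^ne^{i\theta_nx}\big)\,dx .$$
Two integrations by parts give
$$\Lambda_n(\Gamma)=\Lambda_n(\widetilde\Gamma)=(-1)^{n+1}L\theta_n^2c_n .$$
So $c_n=O(n^{-2})$, and the Fourier series converges uniformly to $\widetilde\Gamma$ on $[-L,L]$. Evaluating at $x=L$ gives $\sum_n(-1)^nc_n=1/\sqrt3$. It therefore suffices to prove that $\Lambda_n(\Gamma)>0$ for every $n\ne0$.

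Fix $n\ne0$, and put
$$K(\theta):=\Lambda_n(e^{-i\theta x})=\theta^2\left(\frac{\sin L\theta}{\theta}-(-1)^n\frac{\sin L(\theta-\theta_n)}{\theta-\theta_n}\right)=\frac{\theta\sin L\theta}{1-\theta/\theta_n}.$$
The middle expression shows that
$$|K(\theta)|\le2L\theta^2.\tag{6}$$

The classical integrals
$$2\int_0^\infty\frac{\sin ux}{e^{\pi u}+1}\,du=\frac1x-\frac1{\sinh x},\qquad 2\int_0^\infty\frac{\sin ux}{e^{\pi u}-1}\,du=\coth x-\frac1x$$
give
$$\Gamma(x)=\int_0^\omega e^{-iux}du+\int_0^\infty\frac{e^{-i(\omega+u)x}-e^{-i(\omega-u)x}}{e^{\pi u}+1}\,du+\int_0^\infty\frac{e^{-iux}-e^{iux}}{e^{\pi u}-1}\,du .$$
The exponential decay allows us to apply $\Lambda_n$ under the integral signs. Thus $\Lambda_n(\Gamma)=I_1+I_2+I_3$, where
$$I_1=\int_0^\omega K(u)\,du,\qquad I_2=\int_0^\infty\frac{K(\omega+u)-K(\omega-u)}{e^{\pi u}+1}\,du,\qquad I_3=\int_0^\infty\frac{K(u)-K(-u)}{e^{\pi u}-1}\,du .$$
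We estimate these using $|\theta_n|\ge2\omega$ and the numerical bounds
$$1.31<L<1.32,\qquad 1.18<\omega<1.2,\qquad e^{-\pi\omega}<1/40 .$$

*The term $I_1$.* On $[0,\omega]$ we have $0<1-u/\theta_n\le3/2$. Hence
$$I_1\ge\frac23\int_0^\omega u\sin Lu\,du=\frac2{3L^2}>0.38 .$$

*The term $I_2$.* For $0\le u<\omega$ we have $\sin L(\omega\pm u)=\cos Lu\ge0$. The function $\theta/(1-\theta/\theta_n)$ increases on $[0,2\omega)$. So the integrand of $I_2$ is nonnegative on $[0,\omega)$. Using (6) for $u\ge\omega$, we get
$$I_2\ge-4L\int_\omega^\infty(\omega^2+u^2)e^{-\pi u}du=-8Le^{-\pi\omega}\Big(\frac{\omega^2}\pi+\frac\omega{\pi^2}+\frac1{\pi^3}\Big)>-0.17 .$$

*The term $I_3$.* For $u\ge0$,
$$|K(u)-K(-u)|=|K(u\operatorname{sgn}n)|\,\frac{2u}{|\theta_n|+u}\le\frac{4L^2}\pi u^3 .$$
Since $\int_0^\infty u^3(e^{\pi u}-1)^{-1}du=1/15$, this gives $|I_3|\le4L^2/(15\pi)<0.15$.

Therefore $\Lambda_n(\Gamma)>0.38-0.17-0.15>0$. ∎

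## 4. A trace inequality

**Proposition 2.** *Assume that $\tau$ is finite. Let $S\in\mathcal M$ be positive, let $X\in\mathcal M$ be a self-adjoint contraction, and put $Z=i[S,X]$. Suppose that $-Z$ is unitarily conjugate to $Z$ in $\mathcal M$. Then*
$$\tau\big(w(Z)(3S-XSX)\big)\ge\tau\big(w(Z)Z\big)$$
*for every continuous, nonnegative, nondecreasing function $w$ on $[-\|Z\|,\|Z\|]$.*

*Proof.* The functional $\varphi(C)=\tau(w(Z)C)$ is positive, and it is continuous on $L^2(\mathcal M,\tau)$. If $U\in\mathcal M$ is unitary, both operators $C=\pm UZU^*$ are unitarily conjugate to $Z$. So (4), with $\Phi'=w$, gives
$$|\varphi(UZU^*)|\le\varphi(Z).\tag{7}$$

Write $X=\sqrt3\tanh V$, where $V=V^*$ and $\|V\|\le L/2$. Put
$$T=(\cosh V)^{-1}S(\cosh V)^{-1}\ge0 .$$
The map $\mathcal D(C)=CV-VC$ is a self-adjoint operator on $L^2(\mathcal M,\tau)$ of norm at most $L$. It satisfies $e^{-i\theta\mathcal D}C=e^{i\theta V}Ce^{-i\theta V}$.

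Left and right multiplication by $V$ commute, so the addition formulas for $\cosh$ and $\sinh$ give
$$3S-XSX=3(\cosh V\,T\cosh V-\sinh V\,T\sinh V)=3\cosh(\mathcal D)T,$$
$$Z=i\sqrt3\,(\cosh V\,T\sinh V-\sinh V\,T\cosh V)=i\sqrt3\,\sinh(\mathcal D)T .$$
By the definition of $\Gamma$, it follows that
$$3S-XSX=3e^{i\omega V}Te^{-i\omega V}+\sqrt3\,\Gamma(\mathcal D)Z .$$
The first term on the right is positive. Also $\varphi(\mathcal DZ)=0$, because $w(Z)$ commutes with $Z$. Lemma 1 and (7) now give
$$\varphi(3S-XSX)\ge\sqrt3\sum_nc_n\,\varphi\big(e^{i\theta_nV}Ze^{-i\theta_nV}\big)\ge\sqrt3\Big(c_0-\sum_{n\ne0}|c_n|\Big)\varphi(Z)=\varphi(Z).\qquad∎$$

## 5. Proof of Theorem A

We write $T_+$ for the positive part of a self-adjoint operator $T$.

**Proposition 3.** *Assume that $\tau$ is finite. Let $A\in\mathcal M$ be positive and invertible, and let $X\in\mathcal M$ be a self-adjoint contraction. Suppose that some unitary $J\in\mathcal M$ commutes with $A$ and anticommutes with $X$. Then*
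$$\big(i[\phi_1(A),X]\big)_+\ \prec_w\ \phi_1\big((i[A,X])_+\big).$$

*Proof.* Let $\delta(C)=i[C,X]$, $Y=\delta(A)$ and $N=\frac12(3-X^2)$. For $0\le r\le\frac12$ put
$$S_r=\Big(A^{-1}+\tfrac14(1+X^2)+rN\Big)^{-1},\qquad Z_r=\delta(S_r).$$
Then $S_r\ge0$ and $S_{1/2}=\phi_1(A)$. Since $J$ commutes with $S_r$, we have $JZ_rJ^*=-Z_r$.

**Step 1: the initial point.** We show that
$$\mu_t((Z_0)_+)\le\phi_{1/2}(\mu_t(Y_+))\qquad(t>0).\tag{8}$$
Let $G=(1+iX)/\sqrt2$. This operator is invertible, and
$$G^*G=GG^*=\tfrac12(1+X^2),\qquad G^*CG-GCG^*=\delta(C)\quad(C\in\mathcal M).$$
Put $A_1=G^*AG$ and $A_2=GAG^*$, so that $A_1-A_2=Y$. Taking inverses shows that
$$G^*S_0G=\phi_{1/2}(A_1),\qquad GS_0G^*=\phi_{1/2}(A_2).$$
Let $Q=(1+A_2/2)^{-1}$, a positive contraction. Since $\phi_{1/2}(t)=2-2(1+t/2)^{-1}$ is operator monotone,
$$Z_0=\phi_{1/2}(A_1)-\phi_{1/2}(A_2)\le\phi_{1/2}(A_2+Y_+)-\phi_{1/2}(A_2)=Q^{1/2}\phi_{1/2}\big(Q^{1/2}Y_+Q^{1/2}\big)Q^{1/2}.$$
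Compress this inequality by the support projection of $(Z_0)_+$ and take singular numbers. This gives (8). In particular, $Z_0\le2$.

**Step 2: a differential inequality.** We have $\dot S_r=-S_rNS_r$. Since $\delta$ is a derivation and $\delta(N)=0$,
$$\dot Z_r=-Z_rNS_r-S_rNZ_r .$$
A direct expansion gives
$$NS_r+S_rN=3S_r-XS_rX+\tfrac12\delta(Z_r).$$
Let $H(r,z)$ be a real $C^1$ function that satisfies, for each $r$, the condition
$$z\mapsto z\,\partial_zH(r,z)\ \text{ is nonnegative and nondecreasing on }[-\|Z_r\|,\|Z_r\|].\tag{9}$$
Put $W=Z_r\,\partial_zH(r,Z_r)$. It commutes with $Z_r$, so $\tau(W\delta(Z_r))=0$. By Proposition 2,
$$\tau\big(\partial_zH(r,Z_r)\dot Z_r\big)=-\tau\big(W(NS_r+S_rN)\big)=-\tau\big(W(3S_r-XS_rX)\big)\le-\tau(WZ_r).$$
Together with (5), this yields
$$\frac d{dr}\tau(H(r,Z_r))\le\tau\Big(\big(\partial_rH-z^2\partial_zH\big)(r,Z_r)\Big).\tag{10}$$

**Step 3: a norm bound.** The function $H(r,z)=(z-2)_+^2$ satisfies (9). By (10), $\tau((Z_r-2)_+^2)$ is nonincreasing in $r$. It vanishes at $r=0$ by Step 1, so $Z_r\le2$ for all $r$. Conjugating by $J$ gives $\|Z_r\|\le2$.

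**Step 4: a monotone quantity.** Let $h$ be a convex $C^1$ function on $[0,\infty)$ with $h(0)=h'(0)=0$. Put $\sigma=\frac12-r$ and
$$H(r,z)=h(\phi_\sigma(z_+)).$$
This function is $C^1$ and satisfies $\partial_rH=z^2\partial_zH$. The function $z\,\partial_zH$ vanishes for $z\le0$. For $z\ge 0$ it equals
$$h'(\phi_\sigma(z))\,\frac z{(1+\sigma z)^2}.$$
Both factors are nonnegative and nondecreasing on $[0,2]$, because $\sigma z\le1$ there. So (9) holds by Step 3, and (10) shows that $\tau(H(r,Z_r))$ is nonincreasing. Using (8) and $\phi_{1/2}\circ\phi_{1/2}=\phi_1$, we obtain
$$\tau\big(h((Z_{1/2})_+)\big)\le\tau\big(h(\phi_{1/2}((Z_0)_+))\big)\le\tau\big(h(\phi_1(Y_+))\big).$$

For each $\lambda\ge0$, the function $(x-\lambda)_+$ is a uniform limit of such functions $h$. The same trace inequality therefore holds for it. The proposition now follows from the formula
$$\|T\|_{(t)}=\min_{\lambda\ge0}\big\{t\lambda+\tau((T-\lambda)_+)\big\}\qquad(T\ge0),$$
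in which the minimum is attained at $\lambda=\mu_t(T)$. ∎

**Proof of Theorem A.**

*Finite trace, bounded operators.* Adding $\varepsilon$ to both $A$ and $B$ leaves $AX-XB$ unchanged. By norm continuity we may therefore assume that $A$ and $B$ are invertible. In $M_2(\mathcal M)$, with the trace $\operatorname{Tr}\otimes\tau$, apply Proposition 3 to
$$\begin{pmatrix}A&0\\0&B\end{pmatrix},\qquad\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The two commutators in that proposition have the form
$$\begin{pmatrix}0&iC\\-iC^*&0\end{pmatrix},$$
with $C=\phi_1(A)X-X\phi_1(B)$ and $C=AX-XB$ respectively. Such an operator is conjugate to its negative and has modulus $|C^*|\oplus|C|$. Its positive part therefore has the same singular numbers as $C$. This proves the theorem for $f=\phi_1$.

For $s>0$, the identity $\phi_s(t)=s^{-1}\phi_1(st)$ gives the theorem for $\phi_s$. The case $s=0$ is trivial. Now (3) gives
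$$\|f(A)X-Xf(B)\|_{(t)}\le\int\!\!\int_0^t\phi_s\big(\mu_u(AX-XB)\big)\,du\,d\nu(s)=\big\|f(|AX-XB|)\big\|_{(t)} .$$

*Semifinite trace, bounded operators.* Replace both $A$ and $B$ by $A\oplus B$, and replace $X$ by $\begin{pmatrix}0&X\\0&0\end{pmatrix}$. This lets us assume from now on that $A=B$. By norm approximation, we may also assume in the bounded case that $A$ has finite spectrum.

There is then a net of projections $p_j\uparrow1$ that have finite trace and commute with $A$. Apply the finite case in $p_j\mathcal Mp_j$ to $Ap_j$ and $p_jXp_j$. We get
$$\|p_j[f(A),X]p_j\|_{(t)}\le\int_0^tf\big(\mu_u(p_j[A,X]p_j)\big)\,du\le\int_0^tf\big(\mu_u([A,X])\big)\,du .$$
The duality formula
$$\|T\|_{(t)}=\sup\{|\tau(TC)|:\|C\|\le1,\ \tau(|C|)\le t\}$$
shows that $\|\cdot\|_{(t)}$ is $\sigma$-weakly lower semicontinuous on $\mathcal M$. So we may pass to the limit in $j$.

*Measurable operators.* Let $A_n=\phi_{1/n}(A)$, which is bounded. We have
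$$[A_n,X]=(1+A/n)^{-1}[A,X](1+A/n)^{-1}.$$
The bounded case thus gives $[f(A_n),X]\prec_wf(|[A,X]|)$. Since $f\circ\phi_{1/n}\to f$ locally uniformly and $A$ is $\tau$-measurable, $f(A_n)\to f(A)$ in measure. Lower semicontinuity of $\mu_u$ and Fatou's lemma finish the proof. ∎

## 6. Proof of Theorem B

Put
$$a=\sqrt{\sqrt2-1},\qquad b=\sqrt{\sqrt2+1},\qquad\gamma=a+b .$$
Then $ab=1$, $a^2+b^2=2\sqrt2$ and $\gamma^2=2+2\sqrt2$. For $x\ge0$ define
$$\ell(x)=2x+a^2,\qquad\xi(x)=\big(\gamma-\sqrt{\ell(x)}\,\big)_+,$$
$$\eta(x)=\tfrac12\big(\ell(x)-(\gamma-\xi(x))^2\big),\qquad g(x)=2^{-1/4}\,\xi(x)\big(\ell(x)-e^{i\pi/4}\big).$$
Since $\gamma-\xi=\min(\gamma,\sqrt\ell)$, we have $\eta\ge0$. Expanding the definitions gives two identities:
$$x+y=2+\tfrac12\big(\xi(x)+\xi(y)-\gamma\big)^2+\eta(x)+\eta(y)-\xi(x)\xi(y),\tag{11}$$
$$(x-y)\,\xi(x)\xi(y)=\frac1{2i}\Big(g(x)\overline{g(y)}-\overline{g(x)}g(y)\Big).\tag{12}$$

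**Lemma 4.** *We have $|g(x)|\le1$ for all $x\ge0$.*

*Proof.* Put $u=\sqrt{\ell(x)}\ge a$. If $u\ge\gamma$, then $g(x)=0$. Otherwise $\sqrt2\,|g(x)|^2=F(u)$, where
$$F(u)=(\gamma-u)^2p(u),\qquad p(u)=u^4-\sqrt2u^2+1 .$$
We have $p(a)=\sqrt2a^2$ and $p(b)=\sqrt2b^2$. Hence $F(a)=F(b)=\sqrt2$. Moreover $F'(u)=(\gamma-u)q(u)$, where
$$q(u)=(\gamma-u)p'(u)-2p(u)=-6u^4+4\gamma u^3+4\sqrt2u^2-2\sqrt2\gamma u-2 .$$
The first expression gives $q(b)=(4-2\sqrt2)b^2-2\sqrt2=0$. By Rolle's theorem, $q$ has another zero $c\in(a,b)$. By Descartes' rule of signs, $b$ and $c$ are the only positive zeros of $q$, and both are simple.

Since $q(0)<0$, the function $F$ decreases on $[a,c]$, increases on $[c,b]$ and decreases on $[b,\gamma]$. Thus $F\le\sqrt2$ on $[a,\gamma]$. ∎

By passing to the completion, we may assume that $E$ is a Banach space.

**Lemma 5.** *Let $S,T\in\mathcal A$ be positive, let $\|X\|_E\le1$, and put $Z=SX-XT$. If $\psi\in E^*$ satisfies $\|\psi\|\le1$ and $\psi(Z)=\|Z\|_E$, then*
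$$\operatorname{Re}\psi(SZ+ZT)\ge\|Z\|_E^2 .$$

*Proof.* We may assume $Z\ne0$. Dividing $S$ and $T$ by $\|Z\|_E$, we may assume $\|Z\|_E=1$. Define commuting bounded operators on $E$ by
$$\mathcal P(C)=\xi(S)C+C\xi(T)-\gamma C,\qquad\mathcal Q(C)=\eta(S)C+C\eta(T),$$
and put $\mathcal R=\frac12\mathcal P^2+\mathcal Q$.

For real $u$, the operator $e^{iu\mathcal P}$ multiplies on the left and on the right by unitaries, so it is an isometry. Hence, for $t\ge0$,
$$e^{-t\mathcal P^2/2}=\frac1{\sqrt{2\pi}}\int_{\mathbb R}e^{iu\sqrt t\,\mathcal P}e^{-u^2/2}\,du$$
is a contraction. So is $e^{-t\mathcal Q}$, because $\eta\ge0$. It follows that $\operatorname{Re}\psi(e^{-t\mathcal R}Z)\le1=\psi(Z)$ for all $t\ge0$. Differentiating at $t=0$ gives
$$\operatorname{Re}\psi(\mathcal RZ)\ge0 .$$

Identities (11) and (12) involve only finite sums of products of a function of $x$ and a function of $y$. We may therefore substitute left multiplication by $S$ for $x$, and right multiplication by $T$ for $y$. Applying (11) to $Z$ and (12) to $X$ gives
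$$SZ+ZT=2Z+\mathcal RZ-\xi(S)Z\xi(T),$$
$$\xi(S)Z\xi(T)=\frac1{2i}\big(g(S)Xg(T)^*-g(S)^*Xg(T)\big).$$
By Lemma 4, the last element has norm at most $1$. Hence $\operatorname{Re}\psi(SZ+ZT)\ge2+0-1=1$. ∎

**Proof of Theorem B.** Put $Y=AX-XB$ and
$$Z_s=\phi_s(A)X-X\phi_s(B)=(1+sA)^{-1}Y(1+sB)^{-1}.$$
If $Y=0$, the theorem follows at once from (3). Otherwise $z(s)=\|Z_s\|_E$ is positive and locally Lipschitz, and
$$\dot Z_s=-\phi_s(A)Z_s-Z_s\phi_s(B).$$

Let $s>0$ be a point where $z$ is differentiable. By the Hahn–Banach theorem, choose $\psi\in E^*$ of norm one with $\psi(Z_s)=z(s)$. The nonnegative function $r\mapsto z(r)-\operatorname{Re}\psi(Z_r)$ vanishes at $r=s$, so its derivative vanishes there. Lemma 5, with $S=\phi_s(A)$ and $T=\phi_s(B)$, then gives
$$z'(s)=\operatorname{Re}\psi(\dot Z_s)\le-z(s)^2 .$$
Thus $(1/z)'\ge1$ almost everywhere, and so $z(s)\le\phi_s(z(0))$ for all $s\ge0$. By (3),
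$$\|f(A)X-Xf(B)\|_E\le\int z(s)\,d\nu(s)\le\int\phi_s(\|Y\|_E)\,d\nu(s)=f(\|Y\|_E).\qquad∎$$

## 7. Consequences

**Corollary 6.** *Let $0<\theta<1$.*

*(i) In every C\*-algebra, for $A,B\ge0$ and arbitrary $X$,*
$$\|A^\theta X-XB^\theta\|\le\|X\|^{1-\theta}\,\|AX-XB\|^\theta .$$

*(ii) For positive $\tau$-measurable $A,B$, any $X\in\mathcal M$, and $\theta\le p<\infty$,*
$$\|A^\theta X-XB^\theta\|_{p/\theta}\le\|X\|^{1-\theta}\,\|AX-XB\|_p^\theta .$$

*(iii) For $\theta<p<\infty$, the inequality in (ii) also holds for any von Neumann algebra $\mathcal N$, with $X\in\mathcal N$ and $A,B$ positive elements of the Haagerup space $L^p(\mathcal N)$.*

*Proof.* By homogeneity we may assume $\|X\|=1$. Take $f(t)=t^\theta$.

Part (i) is Theorem B, applied in the unitization. Part (ii) follows from Theorem A, because $\|\cdot\|_{p/\theta}$ is monotone for $\prec_w$ when $p/\theta\ge1$.

For (iii), apply Theorem A in the semifinite crossed product of $\mathcal N$ by a modular group. There $\mu_t(C)=t^{-1/q}\|C\|_q$ for $C\in L^q(\mathcal N)$, by [8, Lemma 4.8]. Both sides of the resulting inequality for $\|\cdot\|_{(1)}$ contain the finite factor $\int_0^1t^{-\theta/p}\,dt$, which cancels. ∎

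Part (i) with $\theta=1/2$ and $A=B$ is Pedersen's conjecture. Part (ii) is the sharp commutator form of the Birman–Koplienko–Solomyak inequality.

As in Ando's paper [1], passing to the inverse function gives the superadditive counterpart of Theorem A.

**Corollary 7.** *Let $k$ be an increasing bijection of $[0,\infty)$ whose inverse is operator monotone, for example $k(t)=t^r$ with $r\ge1$, or $k(t)=e^t-1$. For $A,B,X$ as in Theorem A,*
$$k(|AX-XB|)\ \prec_w\ k(A)X-Xk(B).$$

*Proof.* Apply Theorem A to $k(A)$, $k(B)$ and $f=k^{-1}$. This gives
$$|AX-XB|\prec_wk^{-1}\big(|k(A)X-Xk(B)|\big).$$
The function $k$ is increasing and convex with $k(0)=0$, so it preserves submajorization between positive operators. ∎

## References

1. T. Ando, *Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$*, Math. Z. 197 (1988), 403–409.
2. R. Bhatia, *Matrix Analysis*, Graduate Texts in Mathematics 169, Springer, 1997.
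3. R. Bhatia and F. Kittaneh, *Some inequalities for norms of commutators*, SIAM J. Matrix Anal. Appl. 18 (1997), 258–263.
4. M. Sh. Birman, L. S. Koplienko and M. Z. Solomyak, *Estimates of the spectrum of a difference of fractional powers of self-adjoint operators*, Izv. Vyssh. Uchebn. Zaved. Mat. (1975), no. 3, 3–10.
5. J.-C. Bourin and F. Hiai, *Anti-norms on finite von Neumann algebras*, Publ. Res. Inst. Math. Sci. 51 (2015), 207–235.
6. K. N. Boyadzhiev, *Some inequalities for generalized commutators*, Publ. Res. Inst. Math. Sci. 26 (1990), 521–527.
7. P. G. Dodds and T. K. Dodds, *On a submajorization inequality of T. Ando*, Oper. Theory Adv. Appl. 75, Birkhäuser, 1995, 113–131.
8. T. Fack and H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986), 269–300.
9. D. Herrera, *On the commutator modulus of continuity for operator monotone functions*, arXiv:2311.17448.
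10. T. A. Loring and F. Vides, *Estimating norms of commutators*, arXiv:1301.4252.
11. G. K. Pedersen, *A commutator inequality*, in: Operator Algebras, Mathematical Physics, and Low-Dimensional Topology (Istanbul, 1991), A K Peters, 1993, 233–235.
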